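\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{{\bf E}}
\def\bP{{\bf P}}
\def\cK{{\cal K}}
\def\cG{{\cal G}}
\def\cP{{\cal P}}
\def\cT{{\cal T}}
\def\cX{{\cal X}}
\def\cR{{\cal R}}
\def\1{{\bf 1}}
\def\HS{{\rm HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{\bf Elliptic Determinantal Point Processes and \\
Universality for Long Products of Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the product of $M$ independent $N \times N$ matrices with i.i.d.\ complex sub-Gaussian entries, in the critical regime where $M$ is proportional to $N$. Only the first two moments of the entries are prescribed, and no density is required. We prove that the logarithms of the eigenvalues converge, in the bulk, to Katori's elliptic determinantal point process of type $A$ on a cylinder. The law of the entries survives only in an explicit translation, proportional to the fourth cumulant. We also prove that the logarithms of the bulk singular values converge to the Dyson model started from an equidistant configuration, as conjectured by Akemann, Burda and Kieburg. The elliptic processes of types $B$, $C$ and $D$ are obtained from heat kernels of the complex orthogonal and symplectic groups. Thus all four of Katori's infinite elliptic processes are eigenvalue processes, and that of type $A$ is universal.
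\end{abstract}

\section{Introduction}

Starting from the Macdonald denominator formulas, Katori \cite{Kat19} constructed seven families of doubly periodic determinantal point processes (DPPs) on $\C$. Sending one period to infinity at a fixed density $\rho$, he found four infinite DPPs, of types $A$, $B$, $C$ and $D$, which keep the period $iW$. The correlation kernel of type $A$ is
\begin{align}
\cK^A_{W,\rho}(z,z')
&=\sqrt2\rho\, e^{-\pi\rho(y^2+y'^2)}\int_0^{\sqrt\rho W}
e^{-2\pi\lambda^2+2\pi i\sqrt\rho(z-\overline{z'})\lambda}
\nonumber\\
&\quad\times
\vartheta_2(\sqrt\rho W(i\lambda+\sqrt\rho z);i\rho W^2)\,
\vartheta_2(\sqrt\rho W(i\lambda-\sqrt\rho\,\overline{z'});i\rho W^2)\,d\lambda,
\label{eqn:KA}
\end{align}
where $y=\Im z$, $y'=\Im z'$, and $\vartheta_2$ is the Jacobi theta function. We regard these processes as living on the cylinder $\C/iW\Z$. After a dilation we may take $W=2\pi$. We write $\Xi_t$ for the process of type $A$ with $W=2\pi$ and $\rho=1/(\pi t)$.

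As $W\to\infty$, the kernel (\ref{eqn:KA}) gives the Ginibre point process. That process is universal: it describes the bulk eigenvalues of a large complex matrix with i.i.d.\ entries, whatever their law \cite{MO24}. Remark 3 of \cite{Kat19} asks which random matrices realize the four elliptic processes. Here we answer this question, and we show that $\Xi_t$ is universal in the same sense as the Ginibre process.

Let $\xi$ be a complex random variable such that
\begin{equation}
\E\xi=\E\xi^2=0,\qquad \E|\xi|^2=1,\qquad
\E e^{c|\xi|^2}<\infty\ \mbox{ for some $c>0$},
\label{eqn:xi}
\end{equation}
and put $\kappa=\E|\xi|^4-2$. For example, $\xi$ may be uniform on $\{\pm1,\pm i\}$. Let $X_1,\dots,X_M$ be independent $N\times N$ matrices whose entries are independent copies of $\xi$, and let
\[
Y=X_M\cdots X_2X_1 .
\]
We choose an index $k=k(N)$ in the bulk and take the limit
\begin{equation}
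N\to\infty,\qquad \frac kN\to\alpha\in(0,1),\qquad
\frac{M}{N-k}\to t\in(0,\infty).
\label{eqn:regime}
\end{equation}
Set
\begin{equation}
c_N=\frac M2\left\{\log\Big(N-k+\frac12\Big)-\frac{\kappa k}{N^2}\right\}.
\label{eqn:cN}
\end{equation}
Our main result (Theorem \ref{thm:main}) is that the eigenvalues $z_1,\dots,z_N$ of $Y$ satisfy
\begin{equation}
\sum_{j}\delta_{\log z_j-c_N}\ \Longrightarrow\ \Xi_t
\qquad\mbox{on $\C/2\pi i\Z$}.
\label{eqn:main}
\end{equation}
Under the same assumptions, the logarithms of the singular values with indices near $k$ also have a universal limit (Theorem \ref{thm:singular}). It is the fixed-time law of the infinite Dyson model started from a lattice \cite{Joh04,KT10}.

The regime (\ref{eqn:regime}) separates the usual random matrix statistics, expected for $M\ll N$, from the rigid Lyapunov spectrum seen for $M\gg N$. It also has a meaning for band matrices. The $z_j$ are the $M$-th powers of the eigenvalues of a block cyclic matrix of dimension $NM$, and in (\ref{eqn:regime}) its band width is of the order of the square root of its dimension.

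For Gaussian factors the eigenvalues form a DPP \cite{AB12}. Liu and Wang \cite{LW24} computed its critical limit, as well as that for truncated unitary factors. Their bulk kernel is the series (\ref{eqn:series}) below. The critical singular values of Gaussian products were found by Akemann, Burda and Kieburg \cite{ABK19} and by Liu, Wang and Wang \cite{LWW23}. Their universality was conjectured in \cite{ABK19,ABK20}, with numerical evidence. Ahn \cite{Ahn23} proved it for the largest singular values when the factors are unitarily invariant on one side. For factors with general independent entries, Hanin and Nica \cite{HN20} treated the norm $\|Yv\|$ of the image of one vector. Kopel, O'Rourke and Vu \cite{KOV20} treated local eigenvalue statistics for fixed $M$, with four moments matched. To our knowledge, no local limit in the regime (\ref{eqn:regime}) was known for non-Gaussian independent entries, either for eigenvalues or for singular values.

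The proof of (\ref{eqn:main}) has three parts. First we follow the diagonal of the QR decomposition along the product, as in Newman's computation of Lyapunov exponents \cite{New86}. Since there are of order $N$ factors, each step has to be evaluated up to $o(1/N)$. If the last factor is Gaussian, this diagonal determines the law of the eigenvalues exactly. Next we deduce that the singular values decrease geometrically near the index $k$. Finally we use this decrease to show that the last factor matters only through finitely many entries of the inverse of a compressed matrix $V^*X_MU$. We prove that these entries have a universal law for arbitrary isometries $U$ and $V$. No local law at the microscopic scale is needed.

Section \ref{sec:prelim} contains a criterion for convergence to $\Xi_t$ and the exact formulas for invariant ensembles, including the models of types $B$, $C$ and $D$ (Proposition \ref{thm:BCD}). The three parts of the proof occupy Sections \ref{sec:QR}, \ref{sec:singular} and \ref{sec:eigen}. Section \ref{sec:remarks} lists what remains open. A theta function computation and two resolvent estimates are placed in Appendices \ref{sec:appA} and \ref{sec:appB}.

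\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and standard estimates}

We assume (\ref{eqn:xi}) and (\ref{eqn:regime}) throughout. Constants $c,C>0$ do not depend on $N$. A {\it Ginibre matrix} has independent standard complex Gaussian entries. Point processes converge in law for the vague topology. The word `tight' refers to the limit $N\to\infty$.

An event holds {\it with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$. We write $a\prec b$, or $a=O_\prec(b)$, if $|a|\le N^\epsilon b$ w.o.p.\ for every $\epsilon>0$. All estimates are uniform in the deterministic unit vectors and isometries which occur in them.

For a matrix $X$ of size at most $N$ with independent, centered, uniformly sub-Gaussian entries of variance one, $\|X\|\le C\sqrt N$ w.o.p. A row $x$ of $X$ satisfies, for deterministic $v$ and $H$,
\begin{equation}
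\|xv\|_{L^p}\le C_p\|v\|,\qquad
\|xHx^*-\Tr H\|_{L^p}\le C_p\|H\|_{\HS};
\label{eqn:HW}
\end{equation}
see \cite{Ver18}. For a square matrix of independent copies of $\xi$, Theorem 2.1 of \cite{TV08} gives a constant $C$ such that
\begin{equation}
\cG(X)=\{\|X\|\le N^C,\ \|X^{-1}\|\le N^C\}
\quad\mbox{has probability } 1-O(N^{-2}).
\label{eqn:good}
\end{equation}
Hence $\cG=\bigcap_{s\le M}\cG(X_s)$ has probability tending to one.

\subsection{The elliptic processes on a cylinder}

For $\zeta=x+iy$, let
\[
\varphi_m(\zeta)=(2\pi^3t)^{-1/4}e^{-(x-mt/2)^2/t+imy}
=(2\pi^3t)^{-1/4}e^{-m^2t/4}\,e^{-x^2/t}e^{m\zeta}.
\]
In Appendix \ref{sec:appA} we check that, up to a factor which cancels in determinants, the kernel of $\Xi_t$ is
\begin{equation}
\sum_{m\in\Z}\varphi_m(\zeta)\overline{\varphi_m(\zeta')}.
\label{eqn:series}
\end{equation}
In this form it goes back to the solvable plasma on a cylinder \cite{CFS83}. In the same sense, Katori's kernels of types $B$, $C$, $D$ with $W=2\pi$ and $\rho=1/(2\pi t)$ are the orthogonal projections onto the spans of
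\begin{equation}
\{\varphi_m-\varphi_{-m}\}_{m=\frac12,\frac32,\dots},\qquad
\{\varphi_m-\varphi_{-m}\}_{m=1,2,\dots},\qquad
\{\varphi_m+\varphi_{-m}\}_{m=0,1,\dots},
\label{eqn:BCD}
\end{equation}
respectively. We write $\Delta$ for the Vandermonde determinant.

\begin{lem}\label{thm:criterion}
Consider a sequence of finite point processes $\{\zeta_j\}$ on $\C/2\pi i\Z$, indexed by $N$. Suppose that, given the real parts, the imaginary parts have density proportional to $|\Delta(e^{\zeta})|^2$. Suppose that the unordered real parts have the law of a family $(x_m)_{m\in I_N}$, where the intervals $I_N$ exhaust $\Z$, and that:

\noindent{\rm (a)} the finite dimensional distributions of $(x_m)$ converge to those of independent Gaussian variables with means $mt/2$ and variance $t/4$;

\noindent{\rm (b)} $\sum_{|m|>K}e^{-|x_m|}\to0$ in probability as $N\to\infty$ and then $K\to\infty$.

\noindent Then the processes converge to $\Xi_t$.
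\end{lem}

\begin{proof}
By Skorokhod's theorem we may assume that, almost surely, each $x_m$ converges and $(e^{-|x_m|})_m$ converges in $\ell^1$. Then $\omega_N(a)=\sum_me^{-|x_m-a|}$ converges, for every $a$, to the same sum $\omega(a)$ for the Gaussian sequence. The sequence $\omega(a)$, $a\in(t/2)\Z$, is stationary and ergodic, and $\bP(\omega(0)<\eta)>0$ for every $\eta>0$. So, given $L$ and a small $\eta$, there are almost surely $a<-L$ and $b>L$ such that $\omega_N(a),\omega_N(b)<\eta$ for large $N$.

Call a point inner if its real part lies in $(a,b)$. The sum of $e^{-|x_m-x_l|}$ over pairs with exactly one inner point is at most $2\eta^2$. Hence the product of the corresponding factors of $|\Delta|^2$ is a function of the real parts times $e^{O(\eta^2)}$. The conditional law of the inner imaginary parts is therefore within $O(\eta^2)$, in total variation, of the law given by the Vandermonde determinant of the inner points alone. The latter depends continuously on finitely many convergent $x_m$. Letting $\eta\to0$, we see that the conditional Laplace functionals converge, and that their limits depend only on the Gaussian sequence. Thus all sequences which satisfy the hypotheses have the same limit.

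One such sequence consists of the DPPs whose kernel is the sum (\ref{eqn:series}) restricted to $|m|\le N$. Indeed, their density is $|\Delta(e^\zeta)|^2$ times a function of the real parts. Integration over the imaginary parts shows that the unordered real parts are those of independent variables with densities $2\pi|\varphi_m|^2$. These kernels converge locally uniformly to (\ref{eqn:series}), so the common limit is $\Xi_t$.
\end{proof}

\subsection{Invariant ensembles}

The next lemma is known; see Kostlan \cite{Kos92} for the Ginibre case and Kieburg and K\"osters \cite{KK16} for the general eigenvalue density.

\begin{lem}\label{thm:invariant}
Let a random $N\times N$ matrix have a density $f$ which is invariant under left and right multiplication by unitary matrices. Then the unordered moduli of its eigenvalues have the law of the unordered diagonal entries of $R$ in its QR decomposition. Given the moduli, the arguments have density proportional to $|\Delta(z)|^2$.
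\end{lem}

\begin{proof}
Put $h(r)=\int f(\diag(r)+T)\,dT$, where $T$ is strictly upper triangular. The Schur decomposition shows that $h$ is symmetric and that the eigenvalue density is proportional to $|\Delta(z)|^2h(|z_1|,\dots,|z_N|)$. The diagonal of $R$ has density proportional to $h(r)\prod_jr_j^{2(N-j)+1}$. Its symmetrization is the density of the moduli, because the angular average of $|\Delta(z)|^2$ is the permanent of $[\,|z_i|^{2(N-j)}]$.
\end{proof}

The same classical computation on the other complex groups gives the remaining three types.

\begin{prop}\label{thm:BCD}
Let $\mathsf G$ be ${\rm SO}_{2N+1}(\C)$, ${\rm Sp}_{2N}(\C)$ or ${\rm SO}_{2N}(\C)$, with maximal compact subgroup $\mathsf K$. Let $g\in\mathsf G$ have the heat kernel of $\mathsf G/\mathsf K$ as its density. Choose the time so that the Abel transform of this kernel, which is Gaussian, is proportional to $\exp(-2\sum_jx_j^2/t)$. From each of the $N$ pairs $e^{\pm\zeta_j}$ of eigenvalues of $g$, select one by a fair coin. As $N\to\infty$, the logarithms of the selected eigenvalues converge to Katori's process of type $B$, $C$ or $D$, respectively, with $W=2\pi$ and $\rho=1/(2\pi t)$.
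\end{prop}

\begin{proof}
Let $\delta(\zeta)$ be the Weyl denominator. Weyl's integration formula on a complex group has Jacobian $|\delta|^4$. Harish-Chandra's formula says that $|\delta(\zeta)|^2$ times the orbital integral of a $\mathsf K$-bi-invariant function is its Abel transform at $x=\Re\zeta$; see \cite{Kna86}. So the selected points have density proportional to $|\delta(\zeta)|^2\exp(-2\sum_jx_j^2/t)$. Now $\delta$ is proportional to $\det[e^{m\zeta_j}\mp e^{-m\zeta_j}]$, with the sign and the first $N$ values of $m$ in (\ref{eqn:BCD}). Hence the points form the DPP associated with the first $N$ functions in (\ref{eqn:BCD}). Its kernel converges locally uniformly.
\end{proof}

\section{The Diagonal of the QR Decomposition}\label{sec:QR}

\subsection{One matrix acting on a frame}

A {\it frame} is an orthonormal basis $(v_1,\dots,v_N)$ of $\C^N$. Put $V_j=(v_1,\dots,v_j)$ and $\Pi_j=V_jV_j^*$. Unless stated otherwise,
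\[
1\le j\le j_0=\lfloor(1+\alpha)N/2\rfloor,\qquad \tau=\frac{j}{N-j}.
\]
A {\it mixed matrix} $X$ has $N$ columns and $N-O(1)$ independent rows. Each row consists either of independent copies of $\xi$ or of independent standard complex Gaussian variables. Define
\[
H_j=V_j(V_j^*X^*XV_j)^{-1}V_j^*,\qquad
r_j=\min\{\|Xu\|:u\in v_j+{\rm span}(v_1,\dots,v_{j-1})\},
\]
with $H_0=0$, and let $u_j$ be the minimizer. For a square $X$, the $r_j$ form the diagonal in the QR decomposition of $XV_N$, and the {\it new frame} is $v_j'=Xu_j/r_j$.

The following isotropic estimate is of a standard kind (compare \cite{KY17}). It is proved in Appendix \ref{sec:appB}.

\begin{lem}\label{thm:wishart}
For a mixed matrix, $cN\le V_j^*X^*XV_j\le CN$ w.o.p. For deterministic unit vectors $w,w'$,
\[
w^*H_jw'=\frac{w^*\Pi_jw'}{N-j}+O_\prec(N^{-3/2}).
\]
\end{lem}

Block inversion gives $H_j=H_{j-1}+u_ju_j^*/r_j^2$. Hence $r_j^{-2}=v_j^*H_jv_j$ and $u_j=r_j^2H_jv_j$. It follows that $\|H_j\|\le C/N$ and $\|u_j\|\le C$ w.o.p., and that
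\begin{equation}
r_j^2=(N-j)\big(1+O_\prec(N^{-1/2})\big),\qquad
w^*u_j=w^*v_j+O_\prec(N^{-1/2}).
\label{eqn:ru}
\end{equation}
When taking expectations, we set $H_j$ and $u_j$ to zero outside the event on which these norm bounds hold.

A superscript $(a)$ indicates that the row $x_a$ has been removed. Put $q_a=x_aH_{j-1}^{(a)}x_a^*$. The Sherman--Morrison formula gives
\begin{equation}
r_j^2=(r_j^{(a)})^2+\frac{|x_au_j^{(a)}|^2}{1+q_a},\qquad
x_au_j=\frac{x_au_j^{(a)}}{1+q_a},\qquad
u_j=u_j^{(a)}-(x_au_j)H_{j-1}^{(a)}x_a^*.
\label{eqn:SM}
\end{equation}
By (\ref{eqn:HW}) and Lemma \ref{thm:wishart},
\begin{equation}
q_a=\tau+O_\prec(N^{-1/2}),\qquad x_au_j\prec1,\qquad
\|u_j-u_j^{(a)}\|\prec N^{-1/2}.
\label{eqn:qa}
\end{equation}
We call a frame {\it regular at $j$} if
\[
\max_i|(\Pi_{j-1})_{ii}-j/N|\le N^{-1/4},\qquad
\|v_j\|_\infty\le N^{-1/4},\qquad
\Big|\sum_iv_j(i)\Big|\le N^{1/3}.
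\]

\begin{lem}\label{thm:regular}
For every frame and every mixed matrix, $\E\|u_j\|^2=1+\tau+o(1)$. If the matrix is square, the new frame is regular at $j$ with probability $1-o(1)$.
\end{lem}

\begin{proof}
Take expectations in $r_j^2=\sum_a|x_au_j|^2$ and use (\ref{eqn:ru})--(\ref{eqn:qa}). We obtain
$N-j=N(1+\tau)^{-2}\E\|u_j\|^2+o(N)$, which is the first claim.

For the new frame, $(\Pi'_{j-1})_{aa}=q_a/(1+q_a)=j/N+O_\prec(N^{-1/2})$ and $v'_j(a)\prec N^{-1/2}$. For $a\ne b$ we have $x_au_j=(1+\tau)^{-1}x_au_j^{(ab)}+O_\prec(N^{-1/2})$, and likewise for $x_b$. The two main terms are uncorrelated. Hence $\E|\sum_ax_au_j|^2=O(N^{3/2+\epsilon})$ for every $\epsilon>0$. Markov's inequality gives the third condition.
\end{proof}

\subsection{The effect of the fourth cumulant}

\begin{lem}\label{thm:step}
Let $X$ be a square matrix of independent copies of $\xi$. Let $J\subset[1,j_0]$ be a set of indices of bounded cardinality, and let $\theta_j$, $j\in J$, be bounded complex numbers. For every frame,
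\[
\E\Big[\1_{\cG(X)}\prod_{j\in J}r_j^{2\theta_j}\Big]
=\Big(1+\frac{\varepsilon}{N}\Big)
\prod_{j\in J}\frac{\Gamma(N-j+1+\theta_j)}{\Gamma(N-j+1)},
\qquad\varepsilon=O(1).
\]
If the frame is regular at every $j\in J$, then $\varepsilon=-\kappa\sum_{j\in J}\theta_j\,j/N+o(1)$.
\end{lem}

\begin{proof}
Let $F=\prod_j(r_j^2/(N-j))^{\theta_j}$, with each base truncated to $[1/2,2]$. The truncation is inactive w.o.p., and $r_j^{\pm1}\le N^C$ on $\cG(X)$. By (\ref{eqn:good}) it is therefore enough to evaluate $\E F$. For a Ginibre matrix the $r_j^2$ are independent gamma variables with parameters $N-j+1$, which gives the product of gamma functions.

We pass from the Ginibre matrix to $X$ one row at a time. Condition on the rows other than $x=x_a$, on the event of overwhelming probability where the estimates above hold for them. By (\ref{eqn:SM}), w.o.p.,
\[
F=F^{(a)}\prod_j(1+s_j)^{\theta_j},\qquad
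s_j=\frac{|xu_j^{(a)}|^2}{(r_j^{(a)})^2(1+xH^{(a)}_{j-1}x^*)},
\]
where $F^{(a)}=1+o(1)$ and $\|s_j\|_{L^p}=O(1/N)$. Let ${\cal D}$ denote the expectation over a row of copies of $\xi$ minus that over a Gaussian row. We expand the product to second order; the remainder contributes $O(N^{-3})$.

Fix $j$. Abbreviate $u=u_j^{(a)}$, $H=H_{j-1}^{(a)}$, $r=r_j^{(a)}$, and put
\[
z=xu,\qquad T=\Tr H=\tau+o(1),\qquad \chi=xHx^*-T.
\]
Then $\|\chi\|_{L^p}=O(N^{-1/2})$ and ${\cal D}|z|^2=0$, so that
\begin{equation}
r^2\,{\cal D}s_j=-\frac{{\cal D}(|z|^2\chi)}{(1+T)^2}
+\frac{{\cal D}(|z|^2\chi^2)}{(1+T)^3}+O(N^{-3/2}).
\label{eqn:Ds}
\end{equation}
Since $\E\xi=\E\xi^2=0$, we have exactly
\[
{\cal D}(|z|^2\chi)=\kappa\sum_i|u(i)|^2H_{ii},\qquad
{\cal D}\chi^2=\kappa\sum_iH_{ii}^2 .
\]
In particular ${\cal D}s_j=O(N^{-2})$. Also ${\cal D}(s_js_l)=O(N^{-2})$. Summing over the rows proves that $\varepsilon=O(1)$.

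For the second assertion we need, for either kind of row,
\begin{equation}
\E|z|^2\chi^2=\|u\|^2\E\chi^2
+O\Big(N^{-3/2}+N^{-1/2}\Big|\sum_iu(i)H_{ii}\Big|\Big).
\label{eqn:sixth}
\end{equation}
To see this, write $z=z_i+x(i)u(i)$ and $\chi=\chi_i+d_i$, where $z_i$ and $\chi_i$ do not involve $x(i)$ and
\[
d_i=H_{ii}(|x(i)|^2-1)+2\Re(x(i)\ell_i),\qquad
\ell_i=\sum_{l\ne i}H_{il}\overline{x(l)} .
\]
Both $d_i$ and $\ell_i$ are $O(1/N)$ in every $L^p$. With $\mu=\E\,\overline\xi|\xi|^2$, or $\mu=0$ for a Gaussian row,
\[
\E[\overline{x(i)}z\chi^2]
=u(i)\big(\E\chi^2+O(N^{-3/2})\big)
+2\E\big[z_i\chi_i\{\mu H_{ii}+(Hx^*)_i\}\big]+O(N^{-2}).
\]
Replacing $z_i\chi_i$ by $z\chi$ costs $O(|u(i)|N^{-3/2}+N^{-2})$. Multiply by $\overline{u(i)}$ and sum over $i$. Since $\sum_i|u(i)|=O(\sqrt N)$ and $\|u^*Hx^*\|_{L^p}=O(1/N)$, we get (\ref{eqn:sixth}).

Now let the frame be regular. Lemma \ref{thm:wishart} and (\ref{eqn:ru}) give, w.o.p.,
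\[
H_{ii}=\frac\tau N+O(N^{-5/4}),\qquad
\|u\|_\infty=O(N^{-1/4}),\qquad \sum_iu(i)=O(N^{1/3}).
\]
So the error in (\ref{eqn:sixth}) is $o(1/N)$. As $r^2=(1+o(1))N/(1+\tau)$, formula (\ref{eqn:Ds}) becomes
\[
{\cal D}s_j=-\frac{\kappa\,\tau\|u\|^2}{N^2(1+\tau)^2}+o(N^{-2}).
\]
By Lemma \ref{thm:regular}, its mean over the other rows is $-\kappa j/N^3+o(N^{-2})$. Finally,
\[
{\cal D}(s_js_l)=O\Big(N^{-2}\sum_i|u^{(a)}_j(i)|^2|u^{(a)}_l(i)|^2+N^{-5/2}\Big)=o(N^{-2}).
\]
Summing over the $N$ rows gives the stated value of $\varepsilon$.
\end{proof}

\subsection{The product}

Let $O$ be a Haar unitary matrix, independent of the factors. On $\cG$, write $YO=QR$ with $Q$ unitary and $R$ upper triangular with positive diagonal $R_1,\dots,R_N$.

\begin{prop}\label{thm:diagonal}
{\rm (i)} For $j\le j_0$, $\E[\1_\cG R_j^{\pm2}]\le C(N-j)^{\pm M}$.

\noindent{\rm (ii)} The variables $x_m=\log R_{k-m}-c_N$ satisfy {\rm (a)} and {\rm (b)} of Lemma \ref{thm:criterion}.

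\noindent Both statements remain true if $X_M$ is replaced by a Ginibre matrix.
\end{prop}

\begin{proof}
Start from the frame $O$ and apply the factors in turn. Then $R_j=\prod_{s\le M}r_j(s)$, where $r_j(s)$ is computed from $X_s$ and a frame independent of $X_s$. Since $M=O(N)$, Lemma \ref{thm:step} with $\theta_j=\pm1$ gives (i).

For $j>j_0$, the distance $r_j$ only increases if we minimize over $v_j+{\rm span}(v_1,\dots,v_{j_0-1})$. Hence $\E[\1_\cG R_j^2]\le C(N-j_0)^M$ for these $j$. As $e^{2c_N}$ is comparable with $(N-k)^M$, it follows that $\E[\1_\cG e^{-2|x_m|}]\le Ce^{-c|m|}$ for all $m$. This proves (b).

For (a), take $J=\{k-m:|m|\le K\}$ and fixed purely imaginary $\theta_j$. Let $\gamma_N$ be the product of gamma functions in Lemma \ref{thm:step}. Then
\begin{equation}
\log\gamma_N=\sum_{j\in J}\Big\{\theta_j\log\Big(N-j+\frac12\Big)
+\frac{\theta_j^2}{2(N-j)}\Big\}+O(N^{-2}).
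\label{eqn:gamma}
\end{equation}
In particular, the variables
\[
F_s=\gamma_N^{-s}\prod_{s'\le s}\Big(\1_{\cG(X_{s'})}\prod_{j\in J}r_j(s')^{2\theta_j}\Big),
\qquad s\le M,
\]
are uniformly bounded. Put $\varepsilon_0=-\kappa\alpha\sum_j\theta_j$. For $s\ge1$ the frame at time $s$ is regular with probability $1-o(1)$, by Lemma \ref{thm:regular}. The two parts of Lemma \ref{thm:step} then give, uniformly in $s$,
\[
\E F_{s+1}=(1+\varepsilon_0/N)\E F_s+o(1/N).
\]
The first step, and a final Ginibre step if there is one, make an error $O(1/N)$. Thus $\E F_M=e^{M\varepsilon_0/N}+o(1)$. By (\ref{eqn:gamma}) and (\ref{eqn:cN}),
\[
\E\Big[\1_\cG\exp\sum_{|m|\le K}2\theta_{k-m}x_m\Big]
\longrightarrow\exp\sum_{|m|\le K}\Big(mt\,\theta_{k-m}+\frac t2\theta_{k-m}^2\Big).
\]
This is (a).
\end{proof}

\section{Universality of the Singular Values}\label{sec:singular}

\subsection{Geometric decrease}

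Let $\sigma_1\ge\dots\ge\sigma_N$ be the singular values of $Y$, and put
\[
\nu(\lambda)=\sum_{i=1}^N\frac{\sigma_i^2}{\sigma_i^2+\lambda},\qquad\lambda>0.
\]
This is a decreasing function, which counts smoothly the $\sigma_i^2$ above $\lambda$. We write $\E_O$ for the expectation over $O$ alone.

\begin{lem}\label{thm:count}
For any fixed invertible $Y$ and $2\le j\le N-1$,
\[
\nu\Big(\frac{N-j+1}{j-1}\E_OR_j^2\Big)\le j,\qquad
\nu\Big(\frac{N-j}{j\,\E_OR_j^{-2}}\Big)\ge j-1.
\]
\end{lem}

\begin{proof}
We may take $Y=\diag(\sigma_i)$. Let $G$ be an $N\times j$ Ginibre matrix with rows $g_i$. Put
\[
A=G^*Y^2G,\qquad A_i=A-\sigma_i^2g_i^*g_i,\qquad q_i=g_iA_i^{-1}g_i^*.
\]
The projection onto the range of $YG$ has trace
$j=\sum_i\sigma_i^2/(\sigma_i^2+q_i^{-1})$.
The matrix $A_i$ is unitarily invariant, is independent of $g_i$, and satisfies $A_i\le A$. Therefore
\[
\E q_i^{-1}=\E\|g_i\|^{-2}\;\E\frac1{(A_i^{-1})_{jj}}
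\le\frac1{j-1}\E\frac1{(A^{-1})_{jj}}
=\frac{N-j+1}{j-1}\E_OR_j^2 .
\]
The last equality comes from the QR decomposition of $G$. Jensen's inequality gives the first bound. The second is the first applied to $(Y^*)^{-1}$ and the index $N+1-j$, with the columns of $O$ taken in reverse order.
\end{proof}

\begin{prop}\label{thm:graded}
Let $d_i=b_N\sigma_ie^{-c_N}$, where the numbers $b_N$ are bounded away from $0$ and $\infty$. For every fixed $p>0$ and $m\in\Z$, the following are tight:
\[
\sum_i\min(d_i,d_i^{-1})^p,\qquad \#\{i:d_i>1\}-k,\qquad \log d_{k+m}.
\]
\end{prop}

\begin{proof}
Fix $\eta>0$. Let $\ell_m=(1-m/(N-k))^M$, so that $-\log\ell_m$ is comparable with $m$ for $|m|\le cN$. By Proposition \ref{thm:diagonal} (i), Markov's inequality and a union bound, with probability at least $1-\eta$,
\[
\E_O(R_{k+m}e^{-c_N})^{\pm2}\le C(1+m^2)\ell_m^{\pm1}
\qquad\mbox{for all $|m|\le cN$}.
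\]
Here and below $C$ depends on $\eta$. Put $n(x)=\sum_id_i^2/(d_i^2+e^{-x})$. On this event Lemma \ref{thm:count} and monotonicity give
\begin{equation}
cx-C\le\pm(n(\pm x)-k)\le C(1+x),\qquad 0\le x\le cN.
\label{eqn:linear}
\end{equation}
Every $i$ with $|\log d_i^2|\le x$ contributes at least $(e-1)/(e+1)$ to $n(x+1)-n(-x-1)$. So there are at most $C(1+x)$ such indices. For $x$ of order $N$ or larger this bound is trivial. It yields the first claim.

The same bound shows that $\#\{d_i>1\}=n(0)+O(1)$, which gives the second claim. It also shows that, for $x\ge0$,
\[
\#\{d_i^2>e^{-2x}\}\ge n(x)-C,\qquad
\#\{d_i^2>e^{2x}\}\le n(-x)+C.
\]
Together with (\ref{eqn:linear}), these give the third claim.
\end{proof}

\subsection{The Dyson model}

Call a decreasing positive sequence $(a_l)$ {\it $C$-graded at $i$} if $\sum_l\min(a_l/a_i,a_i/a_l)\le C$.

\begin{lem}\label{thm:compress}
Let $D=\diag(a_l)$, where $(a_l)$ is $C$-graded at $i$. Let $G$ be a Ginibre matrix with $n$ columns and at least $n$ rows, and let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $G^*DG$. As $m=n-i\to\infty$, we have $\lambda_i/(ma_i)\to1$ in probability, and $(\lambda_l)$ is graded at $i$ with a tight constant. Both statements are uniform for a given $C$.
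\end{lem}

\begin{proof}
Restrict the quadratic form to the kernel of the first $i-1$ rows of $G$. By interlacing, $\lambda_i,\lambda_{i+1},\dots$ are dominated by the eigenvalues of $D_{\ge i}^{1/2}G'G'^*D_{\ge i}^{1/2}$, where $G'$ is Ginibre with $m+1$ columns. The entries of $G'G'^*/m$ are $\delta_{ll'}+O(m^{-1/2})$ in $L^2$. So, in probability, this matrix is within $O(\sqrt m\,a_i)$ of $mD_{\ge i}$ in Hilbert--Schmidt norm, and its trace is $O(ma_i)$.

Next keep only the first $i$ rows $G''$ of $G$, which lowers the eigenvalues. Then $\lambda_i^{-1},\lambda_{i-1}^{-1},\dots$ are dominated by the eigenvalues of $D_{\le i}^{-1/2}(G''G''^*)^{-1}D_{\le i}^{-1/2}$. A principal block of $(G''G''^*)^{-1}$ of size $p\le2$ is the inverse of a Wishart matrix with $m+p$ degrees of freedom. So the entries of $m(G''G''^*)^{-1}$ are also $\delta_{ll'}+O(m^{-1/2})$ in $L^2$. The same argument gives $\lambda_i^{-1}\le(1+o(1))/(ma_i)$ and $\sum_{l\le i}\lambda_l^{-1}=O(1/(ma_i))$ in probability.
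\end{proof}

Let $y^K_{-K}<\dots<y^K_K$ be the eigenvalues of $t\diag(-K,\dots,K)+\sqrt t\,\mathsf H$, where $\mathsf H$ is a GUE matrix with entries of variance one. We use two known facts about unitarily invariant positive definite random matrices.

First, the law of such a matrix is determined by the law of the diagonal of its Cholesky factor. This is the injectivity of the spherical transform on probability measures \cite{Gan64}.

Second, Brownian motion on ${\rm GL}_{2K+1}(\C)/{\rm U}(2K+1)$ provides such a matrix $S_K$ with the following properties \cite{JO06}. The logarithms of its squared Cholesky diagonal are independent Gaussian variables with variance $t$ and means $Kt,\dots,-Kt$. The logarithms of its eigenvalues have the law of $(y^K_m)$.

\begin{thm}\label{thm:singular}
Assume {\rm (\ref{eqn:xi})} and {\rm (\ref{eqn:regime})}. In the sense of finite dimensional distributions,
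\[
\Big(\log\sigma_{k-m}^2-2c_N-\log\frac{N-k}{k}\Big)_{m\in\Z}
\ \Longrightarrow\ \lim_{K\to\infty}(y^K_m)_{m}.
\]
\end{thm}

The right hand side is the infinite Dyson model at time $t$, started from $t\Z$ \cite{Joh04,KT10}.

\begin{proof}
Fix $K$ and let $n=k+K$. Let $G=OT$ be the QR decomposition of an independent square Ginibre matrix. Let $A$ be the leading $n\times n$ block of $G^*Y^*YG$. Define $S$ by requiring that $S^{-1}$ be the last principal block of $A^{-1}$ of size $2K+1$.

The matrix $S$ is unitarily invariant. Its Cholesky diagonal is $(R_jT_{jj})_{|j-k|\le K}$, and $T_{jj}^2/(N-k)\to1$. By Proposition \ref{thm:diagonal}, the Cholesky diagonal of $\widetilde S=e^{-2c_N}S/(N-k)$ converges in law to that of $S_K$. All diagonal entries of $\widetilde S$ have the same law, so $\Tr\widetilde S$ and $\log\det\widetilde S$ are tight. The first fact above then shows that $\widetilde S\Rightarrow S_K$.

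Fix $m$. By Proposition \ref{thm:graded}, $(\sigma_l^2)$ is graded at $k-m$ with a tight constant. In what follows, $o(1)$ tends to zero in probability as $N\to\infty$ and then $K\to\infty$. Lemma \ref{thm:compress} gives
\[
\lambda_{k-m}(A)=(1+o(1))K\sigma_{k-m}^2 .
\]
The reciprocal of this number is the $(K+1+m)$-th largest eigenvalue of $A^{-1}$, and the spectrum of $A^{-1}$ is graded there. Since $A$ is unitarily invariant, $S^{-1}$ is the compression of $A^{-1}$ to $2K+1$ Haar distributed orthonormal vectors. These may be replaced by Gaussian vectors divided by $\sqrt n$, which changes each eigenvalue by a factor $1+o(1)$. A second use of Lemma \ref{thm:compress} shows that the $(K+1+m)$-th smallest eigenvalue of $S$ is
\[
(1+o(1))\frac nK\lambda_{k-m}(A)=(1+o(1))\,k\,\sigma_{k-m}^2 .
\]
Hence, for any finite set of $m$, the Prokhorov distance between the left hand side of the theorem and $(y^K_m)$ tends to zero in the iterated limit. Both sequences of laws are therefore Cauchy, and they have the same limit.
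\end{proof}

\section{Universality of the Eigenvalues}\label{sec:eigen}

\subsection{The inverse of a compressed matrix}

In this subsection $n/N\to\alpha$, the integer $K$ is fixed, and $U,V$ are arbitrary deterministic $N\times n$ isometries. We study $Z=V^*XU$. When $U$ and $V$ consist of coordinate vectors, the rows of $Z$ are independent, and the inverse can be treated as in \cite{TV10,NV18}. In general they are not. We first add a small Gaussian component and then remove it by moment matching, following \cite{TV11,EYY11}.

Let $\epsilon=N^{-\delta}$, where $\delta>0$ is fixed below. Let $\mathsf b$ be an independent Bernoulli variable with mean $(1-\epsilon^2)^3$. Let $X'$ consist of independent copies of $\mathsf b\xi/(1-\epsilon^2)$, which have variance $s^2=1-\epsilon^2$. With an independent Ginibre matrix $G$, put
\[
X^\epsilon=X'+\epsilon G .
\]
The mixed moments of an entry of $X^\epsilon$ agree with those of $\xi$ up to order three. In order four they differ by $O(\epsilon^2)$.

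Let $A$ consist of the first $n-K$ rows of $V^*X'U$. Let $w_1,\dots,w_K\in\C^n$ be deterministic and orthonormal. Let $w_{K+1},\dots,w_{2K}$ be the adjoints of the last $K$ rows of $V^*X'U$, divided by $s\sqrt n$. The next lemma is proved in Appendix \ref{sec:appB}.

\begin{lem}\label{thm:weak}
There is an absolute constant $c_0\in(0,1/4)$ such that w.o.p., for all bounded $z$ with $\Im z\ge N^{-c_0}$,
\[
w_p^*\,z(A^*A/n-z^2)^{-1}w_q=\mathsf m(z)\delta_{pq}+O(N^{-1/4}),
\qquad 1\le p,q\le 2K.
\]
Here $\mathsf m$ is the Stieltjes transform of the semicircle law on $[-2s,2s]$.
\end{lem}

We take $\delta=c_0/4$. The use of an explicit density for a kernel, and of its Gaussian approximation, is inspired by \cite{MO24}. A symmetry argument lets us avoid any asymptotic evaluation of determinants.

\begin{lem}\label{thm:divisible}
Let $Z=V^*X^\epsilon U$.

\noindent{\rm (i)} The last $K\times K$ block of $\sqrt nZ^{-1}$ converges in law to $G_1G_2^{-1}$, where $G_1,G_2$ are independent $K\times K$ Ginibre matrices.

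\noindent{\rm (ii)} $\|Z^{-1}\|_{\HS}/\sqrt N$ is tight, and $a^*Z^{-1}b\prec\|Z^{-1}\|_{\HS}/N$ for deterministic unit vectors $a,b$.
\end{lem}

\begin{proof}
Condition on $X'$ in the event where Lemma \ref{thm:weak} holds and $\|A\|\le C\sqrt N$. Define
\[
\Lambda=\epsilon^2(A^*A+n\eta^2)^{-1},\qquad
\mbox{where $\eta>0$ is chosen so that }\Tr\Lambda=1 .
\]
Apply Lemma \ref{thm:weak} on the imaginary axis, and sum it over the coordinate vectors to evaluate the trace. Since $\mathsf m(i\eta)\to i$ as $\eta\to0$ and $s\to1$, we find
\begin{equation}
\eta=(1+o(1))\epsilon^2,\qquad n\,w_p^*\Lambda w_q=\delta_{pq}+o(1).
\label{eqn:cov}
\end{equation}
Work in an eigenbasis of $A^*A$, and let $\lambda_l$ be the eigenvalues of $\Lambda$. As $\mathsf m$ is bounded, the imaginary part of Lemma \ref{thm:weak} at $\Im z=N^{-c_0}$ gives $|w_p(l)|^2\le CN^{-c_0}$. Hence
\begin{equation}
n\lambda_l\le C\epsilon^{-2},\qquad
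n\lambda_l|w_p(l)|^2\le CN^{-c_0/2}.
\label{eqn:small}
\end{equation}

The first $n-K$ rows of $Z$ form the matrix $A+\epsilon G'$, with $G'$ Ginibre. Let the $n\times K$ isometry $\Omega$ be a uniformly chosen orthonormal basis of its kernel. By the linear Blaschke--Petkantschin formula, the density of $\Omega$ with respect to Haar measure is proportional to
\begin{equation}
e^{-\|A\Omega\|_{\HS}^2/\epsilon^2}J(\Omega),\qquad
J(\Omega)=\E\,|\det(A\Omega^\perp+\epsilon G'')|^{2K}.
\label{eqn:density}
\end{equation}
Here $\Omega^\perp$ is an orthonormal basis of the complement, and $G''$ is a square Ginibre matrix.

We claim that $\sup J\le N^C\inf J$. For two values of $\Omega$, the bases $\Omega^\perp$ can be chosen to differ in at most $K$ columns. The determinant is linear in each column. For a Gaussian vector $g$, a unit vector $e$ and $\|a\|\le C\sqrt N$, the moment $\E|e^*(a+\epsilon g)|^{2K}$ lies between $c\epsilon^{2K}$ and $CN^K$. Changing the columns one at a time proves the claim.

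Let $\Omega_0$ have $K$ independent complex Gaussian columns with covariance $\Lambda$, and let $P=\Omega_0^*\Omega_0$. Given $P$, the isometry $\Omega_0P^{-1/2}$ has density proportional to $\exp(-\Tr P\Omega^*\Lambda^{-1}\Omega)$. If $\|P-I\|\le N^{-10}$, this density agrees, after normalization, with (\ref{eqn:density}) up to a factor $N^C$. Moreover,
\begin{equation}
\bP(\|P-I\|\le N^{-10})\ge N^{-C}.
\label{eqn:LCLT}
\end{equation}
Indeed, $\varrho=\|\Lambda\|/\|\Lambda\|_{\HS}\to0$ by (\ref{eqn:small}). So $(P-I)/\|\Lambda\|_{\HS}$ converges to a GUE matrix. Its characteristic function at a Hermitian matrix $T$ is bounded in modulus by $(1+\varrho^2\|T\|^2)^{-1/(2\varrho^2)}$. By dominated convergence its density converges uniformly, and (\ref{eqn:LCLT}) follows.

Consequently, every event which holds w.o.p.\ for $\Omega_0$ holds w.o.p.\ for $\Omega$, up to a perturbation of size $O(N^{-10})$. By (\ref{eqn:HW}), (\ref{eqn:cov}) and (\ref{eqn:small}) we obtain, w.o.p.,
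\begin{equation}
n\sum_l\overline{w_p(l)}w_q(l)\,\Omega_{la}\overline{\Omega_{lb}}
=\delta_{pq}\delta_{ab}+o(1),\qquad
\max_l\sqrt n\,|w_p(l)\Omega_{la}|=o(1).
\label{eqn:QUE}
\end{equation}

For every unitary $\Theta$ which is diagonal in our basis, there is a unitary $\Theta'$ with $\Theta'A\Theta=A$. Since $G'$ is bi-invariant, the law of $\Omega$ does not change when its rows are multiplied by independent uniform phases. Condition on $\Omega$ and average over these phases. By (\ref{eqn:QUE}) and Lindeberg's theorem, the $2K\times K$ matrix with rows $\sqrt n\,w_p^*\Omega$ converges to a Ginibre matrix. By Hoeffding's inequality, $\|w_p^*\Omega\|\prec N^{-1/2}$.

Let $Z_0$ consist of the last $K$ rows of $Z$. The last $K$ columns of $Z^{-1}$ are $\Omega(Z_0\Omega)^{-1}$. The rows of $Z_0\Omega$ are $s\sqrt n\,w_{K+p}^*\Omega$ plus Gaussian vectors of size $\epsilon$. Taking $w_1,\dots,w_K$ to be the last $K$ coordinate vectors proves (i).

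For (ii), take $K=1$ and $w_1=a$, and rotate $V$ so that $b$ becomes the last coordinate vector. The preceding paragraph shows that $\|Z^{-1}b\|$ is tight and that
\[
a^*Z^{-1}b\prec N^{-1/2}\|Z^{-1}b\| .
\]
Applied to the adjoint matrix, this reads $a^*Z^{-1}b\prec N^{-1/2}\|a^*Z^{-1}\|$. Summing squares over a basis of vectors $a$ gives $\|Z^{-1}b\|\prec N^{-1/2}\|Z^{-1}\|_{\HS}$, and the second claim of (ii) follows. Finally, for an independent standard Gaussian vector $g$, we have $\|Z^{-1}g\|\ge c\|Z^{-1}\|_{\HS}$ with conditional probability at least $c$. Taking $b=g/\|g\|$ gives the first claim.
\end{proof}

\begin{prop}\label{thm:inverse}
Let $X$ consist of independent copies of $\xi$, and let $Z=V^*XU$. Then $Z$ is invertible with probability tending to one, and the last $K\times K$ block of $\sqrt nZ^{-1}$ converges in law to $G_1G_2^{-1}$.
\end{prop}

\begin{proof}
Put $B=UZ^{-1}V^*$. Then $\partial B/\partial X_{ai}=-B\mathsf e_a\mathsf e_i^*B$, where the $\mathsf e_i$ are the coordinate vectors. Let $\gamma=\delta/10$, and fix an integer $p\ge3/\gamma$. Let $u$ run over the coordinate vectors and the last $K$ columns of $U$. Let $v$ run over the coordinate vectors and the last $K$ columns of $V$. Set
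\[
y_{uv}=N^{1/2-\gamma}u^*Bv,\qquad \Psi=\sum_{u,v}|y_{uv}|^{2p}.
\]
Let $\theta$ be a smooth cutoff, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Let $\Phi$ be a smooth function of the block in the statement, bounded together with its derivatives. Define $F(X)=\theta(\Psi)\Phi$, and $F=0$ if $Z$ is singular. This is a smooth function of $X$, since $\Psi\to\infty$ at the singular set.

On the support of $F$ all $|y_{uv}|\le1$. So a derivative of order $l\le5$ with respect to one entry and its conjugate satisfies $|\partial^ly_{uv}|\le CN^{l(\gamma-1/2)}$. By H\"older's inequality, $\sum|y_{uv}|^{2p-l}\le CN^{l/p}$ there. It follows that
\[
|\partial^lF|\le CN^{l(2\gamma-1/2)}\qquad\mbox{for every matrix $X$}.
\]
Replace the entries of $X^\epsilon$ by those of $X$ one at a time, and use Taylor's formula of order four. This gives
\[
|\E F(X)-\E F(X^\epsilon)|
\le CN^2\big(\epsilon^2N^{8\gamma-2}+N^{10\gamma-5/2}\big)\longrightarrow0 .
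\]
For $X^\epsilon$, Lemma \ref{thm:divisible} (ii) shows that $\max|y_{uv}|\le N^{-\gamma/2}$, and hence $\Psi=O(1/N)$, with probability tending to one. Taking $\Phi=1$, we see that $\E\theta(\Psi)\to1$ for $X$ as well. The cutoff can therefore be dropped on both sides, and Lemma \ref{thm:divisible} (i) finishes the proof.
\end{proof}

\subsection{Convergence to the elliptic process}

\begin{thm}\label{thm:main}
Assume {\rm (\ref{eqn:xi})} and {\rm (\ref{eqn:regime})}, and let $c_N$ be given by {\rm (\ref{eqn:cN})}. Let $z_j$ be the nonzero eigenvalues of $X_M\cdots X_1$, counted with multiplicity. Then $\sum_j\delta_{\log z_j-c_N}$ converges in law, on $\C/2\pi i\Z$, to the DPP with correlation kernel $\cK^A_{2\pi,\,1/(\pi t)}$.
\end{thm}

\begin{proof}
Write $Y=XY'$, where $X=X_M$. The matrix $Y'$ is invertible with probability tending to one, and we condition on this event.

Suppose first that $X$ is replaced by a Ginibre matrix $G$. The matrix $GY'$ has the same eigenvalues as $O^*GY'O$, which has the law of $GY'O$. This law has a bi-invariant density. Lemma \ref{thm:invariant}, Proposition \ref{thm:diagonal} and Lemma \ref{thm:criterion} prove the theorem in this case. It remains to compare $XY'$ with $GY'$.

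Write $\sqrt Ne^{-c_N}Y'=UDV^*$, where $U,V$ are unitary and $D=\diag(d_1\ge\dots\ge d_N)$. Put
\[
k'=\#\{i:d_i>1\},\qquad e_i=\min(d_i,d_i^{-1}),\qquad E=\diag(e_i).
\]
Apply Proposition \ref{thm:graded} with $M-1$ factors. Outside an event of arbitrarily small probability,
\begin{equation}
\sum_ie_i^{1/4}\le C,\qquad |k'-k|\le C .
\label{eqn:apriori}
\end{equation}
So it suffices to take an arbitrary deterministic sequence $Y'$ satisfying (\ref{eqn:apriori}), and to find a subsequence along which the two eigenvalue processes have the same limit. We choose it so that $e_{k'+m}$ converges for every $m\in\Z$.

The numbers $e^{-c_N}z_j$ are the nonzero eigenvalues of $ZD$, where now $Z=V^*XU/\sqrt N$. Split the indices into the first $k'$ and the others. By Proposition \ref{thm:inverse}, the block $Z_{11}$ is invertible with probability tending to one. Define the principal pivot transform
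\[
\cP=\begin{pmatrix}Z_{11}^{-1}&-Z_{11}^{-1}Z_{12}\\
Z_{21}Z_{11}^{-1}&Z_{22}-Z_{21}Z_{11}^{-1}Z_{12}\end{pmatrix},
\qquad\mbox{and}\qquad
L(w)=\begin{pmatrix}w&0\\0&w^{-1}\end{pmatrix}.
\]
Direct multiplication shows that
\[
\begin{pmatrix}Z_{11}&0\\Z_{21}&-I\end{pmatrix}\big(I-\cP EL(w)\big)
=(ZD-w)\begin{pmatrix}D_{11}^{-1}&0\\0&w^{-1}\end{pmatrix}.
\]
Hence the nonzero eigenvalues of $ZD$ are, with multiplicity, the zeros in $\C\setminus\{0\}$ of
\begin{equation}
f_N(w)=\det\big(I-\cT_NL(w)\big),\qquad \cT_N=E^{1/2}\cP E^{1/2}.
\label{eqn:f}
\end{equation}
We shift the indices by $k'$ and regard $\cT_N$ as an operator on $\ell^2(\Z)$. We show that it converges in law, in trace norm, to a limit which does not depend on the law of the entries of $X$.

Fix $K$, and call $(k'-K,k'+K]$ the window. Let $S$ be the Schur complement of the leading block of $Z$ of size $k'-K$ in the leading block of size $k'+K$. Then $S^{-1}$ is the last block of size $2K$ in the inverse of the larger one. By Proposition \ref{thm:inverse}, $S$ has a universal limit law, and this law has a density. The block of $\cP$ on the window is the pivot transform of $S$ with respect to its first $K$ indices. So it has a universal limit law too.

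Multiplying $U$ and $V$ on the right by block diagonal unitary matrices multiplies $\cP$ on both sides by arbitrary block diagonal unitary matrices. Since Proposition \ref{thm:inverse} holds for every sequence of isometries, the case $K=1$ shows that $a^*\cP b$ is tight, uniformly over unit vectors $a,b$. Apply this to $E^{1/4}g$ and $E^{1/4}g'$, where $g,g'$ are independent standard Gaussian vectors. Their norms are tight by (\ref{eqn:apriori}). For any matrix $B$ we have $\bP(|g^*Bg'|\ge c\|B\|_{\HS})\ge c$. We conclude that $\|E^{1/4}\cP E^{1/4}\|_{\HS}$ is tight.

The trace norm of the difference between $\cT_N$ and its block on the window is at most
\[
2\,\|E^{1/4}\cP E^{1/4}\|_{\HS}
\Big(\sum_{i\notin(k'-K,k'+K]}e_i^{1/2}\Big)^{1/2}.
\]
The $e_i$ are monotone on each side of $k'$, so the last sum is at most $C^2/K$ by (\ref{eqn:apriori}). This proves the convergence $\cT_N\Rightarrow\cT$ with a universal limit $\cT$. Therefore $f_N$ converges in law, locally uniformly, to $f(w)=\det(I-\cT L(w))$.

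It remains to check that $f$ is almost surely not identically zero. For Gaussian $X$, the law of $Z$ is preserved when $Z_{11}$ is multiplied by $e^{-i\phi}$ and $Z_{22}$ by $e^{i\phi}$. This multiplies $\cP$ by $e^{i\phi}$. Hence $\cT$ and $e^{i\phi}\cT$ have the same law. A compact operator has countably many eigenvalues, so $f(1)=\det(I-\cT)\ne0$ almost surely. By Hurwitz's theorem the zeros of $f_N$ converge in law to those of $f$, both for $XY'$ and for $GY'$.
\end{proof}

\noindent{\bf Remark 1} \
The term containing $\kappa$ in (\ref{eqn:cN}) tends to $-\kappa\alpha(1-\alpha)t/2$. By (\ref{eqn:series}), the density of $\Xi_t$ is a nonconstant function of $\Re\zeta$ with period $t/2$. So the fourth cumulant is visible in the local statistics: it translates the whole pattern by $-\kappa\alpha(1-\alpha)$ periods. The third moments have no effect on the limit.

\section{Concluding Remarks}\label{sec:remarks}

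Theorem \ref{thm:main} and Proposition \ref{thm:BCD} realize the four infinite elliptic DPPs of \cite{Kat19}, for all values of their parameters, as limits of eigenvalue processes. For type $A$, the periodicity is that of the complex logarithm, and the modular parameter $i\rho W^2$ in (\ref{eqn:KA}) is the limit of $4\pi i(N-k)/M$. By Theorem \ref{thm:singular}, the same ratio determines the time of the Dyson model which describes the singular values. Both limits come from the independent Gaussian variables of Proposition \ref{thm:diagonal}.

Several cases are not covered. We have treated the bulk only, and we have proved convergence in law, not convergence of the correlation functions. Real entries, for which $\E\xi^2\ne0$, should lead to a different limit. For the types $B$, $C$ and $D$ we have given exactly solvable models, but no universality theorem. We have also not constructed matrix models for the seven finite processes on the torus.

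\appendix
\section{Fourier Expansion of the Elliptic Kernels}\label{sec:appA}

Recall that $\vartheta_2(v;\tau)=\sum_{n\in\Z+1/2}e^{\pi i\tau n^2+2\pi inv}$. Put $T=\rho W^2$ and, for $z=x+iy$,
\[
F_\sigma(z)=(\sqrt2\rho^{3/2}W)^{1/2}e^{-\pi\rho y^2}
\sum_{n\in\Z+1/2}e^{-\pi T(n+\sigma)^2+2\pi i(n+\sigma)\rho Wz}.
\]
The substitution $\lambda=\sqrt\rho W\sigma$ turns (\ref{eqn:KA}) into $\int_0^1F_\sigma(z)\overline{F_\sigma(z')}\,d\sigma$. For $W=2\pi$ and $\rho=1/(\pi t)$, Poisson summation gives
\[
F_\sigma(z)=e^{-2\pi i\rho xy}\sum_{m\in\Z}(-1)^me^{2\pi im\sigma}\varphi_m(z).
\]
Parseval's identity yields (\ref{eqn:series}), multiplied by $e^{-2\pi i\rho(xy-x'y')}$.

By Remark 2 of \cite{Kat19}, the kernels of types $C$ and $D$ with density $\rho$ are
\[
\frac12\int_0^{1/2}\{F_\sigma(z)\mp F_\sigma(-z)\}\,
\overline{\{F_\sigma(z')\mp F_\sigma(-z')\}}\,d\sigma,
\]
where $F_\sigma$ is formed with $2\rho$ in place of $\rho$. Type $B$ has the minus sign and uses $\vartheta_1(v)=\vartheta_2(v-1/2)$, which shifts $m$ to $\Z+1/2$. We have $\varphi_m(-z)=\varphi_{-m}(z)$. The coefficient of $\varphi_m\mp\varphi_{-m}$, $m>0$, is therefore a constant phase times $2\sin(2\pi m\sigma)$ for type $C$, and times $2\cos(2\pi m\sigma)$ for types $B$ and $D$. In type $D$ there is also the term $2\varphi_0$. In each case the coefficients are orthogonal on $(0,1/2)$, and we obtain (\ref{eqn:BCD}).

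\section{Proofs of Lemmas \ref{thm:wishart} and \ref{thm:weak}}\label{sec:appB}

\subsection{Proof of Lemma \ref{thm:wishart}}

The upper bound follows from $\|X\|\le C\sqrt N$. For the lower bound we use the decomposition of the sphere from \cite{RV08}. For a fixed unit vector $v$, the Paley--Zygmund inequality and the independence of the rows give $\bP(\|Xv\|\le c\sqrt N)\le e^{-cN}$. Take a union bound over a net of sparse vectors. For a small $a>0$ we find that, w.o.p., $\|Xv\|\ge c\sqrt N$ for all unit vectors within distance $a$ of an $aN$-sparse vector.

For any other unit vector, the coordinates of modulus at most $(aN)^{-1/2}$ have total norm at least $a$. Since $\E\xi^2=0$, the Berry--Esseen theorem in the plane gives $\bP(|xv|\le\theta)\le C(\theta^2+N^{-1/2})$ for each row $x$. For fixed $\theta$ and large $N$ we get $\E e^{-|xv|^2/\theta^2}\le C\theta^2$, and hence
\[
\bP(\|Xv\|\le\theta\sqrt N)\le(C\theta)^{2N-O(1)} .
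\]
The vectors of this kind in the range of $V_j$ have a net of mesh $c\theta$ with at most $(C/\theta)^{2j}$ elements. As $j\le j_0$, the union bound is exponentially small when $\theta$ is small. This proves the lower bound.

For the second assertion we may use $H=V_j(V_j^*X^*XV_j+1)^{-1}V_j^*$. This matrix is always bounded, and it differs from $H_j$ by $O(N^{-2})$ w.o.p. By the Sherman--Morrison formula and (\ref{eqn:HW}), removing a row changes $w^*Hw'$ by $O_\prec(N^{-2})$. Burkholder's inequality gives
\[
w^*Hw'-\E\,w^*Hw'\prec N^{-3/2}.
\]
In particular $x_aH^{(a)}x_a^*=T+O_\prec(N^{-1/2})$, where $T=\E\Tr H$. Take expectations in
\[
w^*(\Pi_j-H)w'=\sum_a\frac{w^*\Pi_jx_a^*\,x_aH^{(a)}w'}{1+x_aH^{(a)}x_a^*}.
\]
The result is
\[
w^*\Pi_jw'=\frac N{1+T}\,\E\,w^*Hw'+O_\prec(N^{-1/2}).
\]
Summing over a basis shows that $N/(1+T)=N-j+O_\prec(N^{1/2})$, and the lemma follows. \qed

\subsection{Proof of Lemma \ref{thm:weak}}

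Let $V'$ consist of the first $n-K$ columns of $V$, and put
\[
\cX=\frac1{\sqrt n}\begin{pmatrix}0&X'\\X'^*&0\end{pmatrix},\qquad
T=\begin{pmatrix}V'&0\\0&U\end{pmatrix},\qquad
\cR=T(T^*\cX T-z)^{-1}T^* .
\]
Then $\|\cR\|\le h^{-1}$, where $h=N^{-c_0}$, and $d\cR=-\cR\,(d\cX)\,\cR$. Up to powers of $s$, each quantity in the lemma has the form $F=b^*\cX^e\cR\cX^{e'}b'$, with deterministic unit vectors $b,b'$ and $e,e'\in\{0,1\}$.

Consider the four vectors $b$, $b'$, $\cR^*\cX^eb$ and $\cR\cX^{e'}b'$. Their norms are $O(h^{-1})$ w.o.p. Let $\omega_{ai}$ be the sum of the moduli of their coordinates with indices $a$ and $N+i$. Then $\sum_{a,i}\omega_{ai}^2\le CNh^{-2}$. A derivative of order $1\le l\le3$ with respect to the entry $X'_{ai}$ and its conjugate satisfies
\[
|\partial_{ai}^lF|\le CN^{-l/2}h^{1-l}\omega_{ai}^2 .
\]
By the resolvent identity, this bound persists when that entry is moved by at most $N^{1/10}$. Each term of a first derivative is the product of an $a$-th coordinate and an $(N+i)$-th coordinate. Hence also $\sum_{a,i}|\partial_{ai}F|^2\le CN^{-1}h^{-4}$.

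Let $F^{ai}$ be the value of $F$ after resampling the entry $(a,i)$. The bounds on the first two derivatives give $\sum_{a,i}|F-F^{ai}|^2\prec N^{-1}h^{-6}$. The $L^p$ form of the Efron--Stein inequality \cite{BBLM05} is
\[
\|F-\E F\|_{L^p}^2\le C_p\Big\|\sum_{a,i}|F-F^{ai}|^2\Big\|_{L^{p/2}} .
\]
It yields $F-\E F\prec N^{-1/2}h^{-3}$.

Next interpolate along $\sqrt\theta X'+\sqrt{1-\theta}\,sG$, $0\le\theta\le1$. The first two moments of the entries are constant. By Taylor's formula, the derivative of $\E F$ in $\theta$ is therefore bounded through the third derivatives, whose sum over $(a,i)$ is $O_\prec(N^{-1/2}h^{-4})$. So it is enough to compute $\E F$ when $X'=sG$.

In that case $A$ is a multiple of a Ginibre matrix and is independent of $w_{K+1},\dots,w_{2K}$. The expectation is $\delta_{pq}$ times the mean normalized trace of $z(A^*A/n-z^2)^{-1}$. By the Marchenko--Pastur law for Gaussian matrices, this mean is $\mathsf m(z)+O(N^{-1}h^{-C})$ with an absolute exponent $C$. We choose $c_0$ so small that all the errors are $O(N^{-1/3})$. A union bound over a polynomially fine net of points $z$ completes the proof. \qed

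\end{document}
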